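\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=.9in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\Fr}{\mathfrak{F}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\ux}{\underline{x}}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
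\newcommand{\ga}{\gamma}
\newcommand{\p}{\partial}
\newcommand{\wto}{\overset{*}{\rightharpoonup}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Global Coulomb Mean-Field Convergence without Regularity]{Global Mean-Field Convergence of Coulomb Systems without Regularity: Estimates and Counterexamples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that first-order Coulomb particle systems in dimension $d\geq3$ converge to their mean-field limit for all times when the limiting density is merely bounded. For conservative dynamics, this was known only for short times and for polynomially small initial modulated energy. We show that an initial modulated energy of size $\varepsilon\leq 1$ grows to at most $C(\varepsilon+N^{-2/d})^{\exp(-Ct)}$. More generally, convergence holds for Coulomb and super-Coulomb Riesz interactions when the limiting velocity has an Osgood modulus of continuity, which covers Yudovich's class of unbounded densities. We then show that neither the loss of exponent nor the hypothesis on the initial energy can be removed. For some bounded densities, the exponent drops immediately. Moreover, weak convergence of the initial empirical measures does not imply mean-field convergence in any dimension $d\geq3$.
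\end{abstract}

\maketitle

\section{Introduction}

\subsection{Coulomb systems}
Let $d\geq3$, and let $\g(x)=c_d|x|^{2-d}$ be the fundamental solution of $-\Delta$. Fix a real $d\times d$ matrix $\M$ with $\M\xi\cdot\xi\leq0$ for all $\xi\in\R^d$. We study the system
\begin{equation}\label{eq:ode}
\dot x_i=\frac1N\sum_{j\neq i}\M\nabla\g(x_i-x_j),\qquad 1\leq i\leq N,
\end{equation}
started from distinct points. The energy $N^{-2}\sum_{i\neq j}\g(x_i-x_j)$ does not increase, so no collisions occur and the solution $\ux_N=(x_1,\dots,x_N)$ is global. Our main interest is the \emph{conservative} case, in which $\M=\J$ is antisymmetric and the energy is constant. For $d=3$, this is the point vortex model of quasi-geostrophic flow. The choice $\M=-\mathbf I$ gives the gradient flow.

As $N\to\infty$, the empirical measure $\om_N\coloneqq\frac1N\sum_i\delta_{x_i}$ should approach a solution of
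\begin{equation}\label{eq:pde}
\p_t\om+\dv(u\om)=0,\qquad u=\M\nabla\g*\om,\qquad\om(0)=\om^0.
\end{equation}
In the conservative case, this equation is globally well posed in $L^1\cap L^\infty$ by Yudovich's argument \cite{Y63}, and the $L^\infty$ norm is both conserved and scaling-critical. The velocity of such a solution is in general only log-Lipschitz.

We compare a configuration with a probability density $\mu$ through the \emph{modulated energy}
\begin{equation}\label{eq:ME}
\Fr_N(\ux_N,\mu)\coloneqq\iint_{x\neq y}\g(x-y)\,d(\om_N-\mu)(x)\,d(\om_N-\mu)(y).
\end{equation}
For solutions of \eqref{eq:ode} and \eqref{eq:pde}, we abbreviate $\Fr_N(t)\coloneqq\Fr_N(\ux_N(t),\om(t))$.

\subsection{Prior results}
After work of Schochet \cite{Sch} and Duerinckx \cite{Due}, Serfaty \cite{Ser} proved that $\Fr_N(0)\to0$ implies $\Fr_N(t)\to0$ as long as $u$ is Lipschitz. Under the same assumption, Rosenzweig and Serfaty \cite{RS} bounded $|\Fr_N(t)|$ by a multiple of $|\Fr_N(0)|+N^{-2/d}$, with the optimal power of $N$.

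Rosenzweig removed the Lipschitz assumption for planar point vortices in \cite{R2}. In \cite{R3}, he treated conservative systems in dimension $d\geq3$ with $\om^0\in L^\infty$. For configurations of bounded energy, his estimate reads
\begin{equation}\label{eq:old}
|\Fr_N(t)|\leq\Big(|\Fr_N(0)|+CtN^{-\frac{2}{d^2-2}}\ln N\Big)N^{Ct}.
\end{equation}
This yields convergence only if $\Fr_N(0)$ decays like a power of $N$, and then only for a short time. He expected the time restriction to be removable \cite[Remark 1.4]{R3}.

Two recent papers remove it in other settings. Hess-Childs, Rosenzweig, and Serfaty \cite{HRS} treat Riesz interactions with densities in critical Sobolev spaces. In the Coulomb case these are $\dot W^{d/p,p}$ with $1<p<\infty$, which excludes, for instance, vortex patches. They also show that the commutator estimate behind \cite{Ser,RS} fails when $\nabla u$ is only in $BMO$. Jiang, Qiao, Wu, and Zhang \cite{JQWZ} treat the Coulomb gradient flow with bounded density, and super-Coulomb gradient flows with critical Besov regularity. Their argument absorbs the rough part of the velocity into the dissipation, which is absent in the conservative case. We also mention the multiscale method of Nguyen and Serfaty \cite{NS}, which allows very general forces but requires a smooth limit.

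\subsection{Overview of main results}
Our first theorem removes both restrictions in \eqref{eq:old}. We write $\Pc$ for the set of probability measures on $\R^d$.

\begin{thm}[Main result I]\label{thm:main}
Let $d\geq3$. There is a constant $C=C(d,\M)$ with the following property. Let $\om:[0,T]\to\Pc$ be a weak solution of \eqref{eq:pde} with $\|\om(t)\|_{L^\infty}\leq m$ on $[0,T]$, let $\ux_N$ solve \eqref{eq:ode}, and set
\[
\Ec_N(t)\coloneqq m^{\frac2d-1}|\Fr_N(t)|+N^{-\frac2d}.
\]
Then
\begin{equation}\label{eq:main}
\Ec_N(t)\leq C\max\Big\{\Ec_N(0),\ \Ec_N(0)^{\exp(-Cmt)}\Big\},\qquad0\leq t\leq T.
\end{equation}
In the conservative case, this holds for every $\om^0\in\Pc\cap L^\infty$ and all $t\geq0$, with $m=\|\om^0\|_{L^\infty}$.
\end{thm}

\begin{cor}\label{cor:main}
In the setting of Theorem \ref{thm:main}, for every $s<-d/2$,
\begin{equation}\label{eq:Hs}
\|\om_N(t)-\om(t)\|_{H^s}^2\lesssim_{d,s,m}\Ec_N(t)+N^{1+\frac{2s}d}.
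\end{equation}
Hence $\Fr_N(0)\to0$ implies that $\om_N\to\om$ in $L^\infty([0,T];H^s)$ and that $\om_N(t)\wto\om(t)$ for every $t\leq T$. If the initial positions are independent with law $\om^0$, then
\[
\E\sup_{0\leq t\leq T}\Ec_N(t)\lesssim_{d,\M}N^{-\frac2d\exp(-CmT)}.
\]
\end{cor}

Theorem \ref{thm:main} follows from an estimate that allows any modulus of continuity for the velocity, unbounded densities, and more singular interactions. The Coulomb case is $\al=1$.

\begin{thm}[Main result II]\label{thm:osg}
Let $d\geq1$, $0<\al\leq1$, and $2\al<d$. In \eqref{eq:ode}--\eqref{eq:ME}, let $\g=c_{d,\al}|x|^{2\al-d}$ be the kernel of $(-\Delta)^{-\al}$. Let $q\in[2,\infty]$ satisfy $q>\frac d{2\al}$, and let $m\geq1$. Suppose that $\om:[0,T]\to\Pc$ is a weak solution with bounded velocity such that
\[
\|\om(t)\|_{L^q}\leq m,\qquad|u(t,x)-u(t,y)|\leq\Omega(|x-y|),
\]
where $\Omega:(0,\infty)\to(0,\infty)$ is concave and nondecreasing. Then every solution of \eqref{eq:ode} satisfies
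\begin{equation}\label{eq:osg}
|\Fr_N(t)|\leq Cm^2\ep(t)^{2\al},\qquad0\leq t\leq T,
\end{equation}
where $\ep$ is defined by
\begin{equation}\label{eq:eps}
\ep(0)^{2\al}=|\Fr_N(0)|+N^{\frac1q-\frac{2\al}d},\qquad\int_{\ep(0)}^{\ep(t)}\frac{dr}{\Omega(r)}=Bt,
\end{equation}
with constants $B=B(d,\al)$ and $C=C(d,\al,q)$. In particular, if $\int_0^1dr/\Omega(r)=\infty$ and $\Fr_N(0)\to0$, then $\Fr_N\to0$ uniformly on $[0,T]$.
\end{thm}

This covers the analogue of Yudovich's uniqueness class of unbounded vorticities \cite{Y95}, which includes densities with $\ln\ln(1/|x|)$ singularities.

\begin{cor}\label{cor:yud}
Let $d\geq3$ and let $\g$ be the Coulomb potential. Let $\om:[0,T]\to\Pc$ be a weak solution with $\|\om(t)\|_{L^p}\leq\Theta(p)$ for $2d\leq p<\infty$, where $\Theta$ is nondecreasing and $\int^\infty\frac{dp}{p\Theta(p)}=\infty$. If $\Fr_N(0)\to0$, then $\Fr_N\to0$ uniformly on $[0,T]$.
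\end{cor}

The remaining results concern the conservative Coulomb system. The first shows that the exponent in \eqref{eq:main} must deteriorate. In particular, taking $\eta=2/d$, the rate of \cite{RS} fails for bounded densities.

\begin{thm}[Loss of exponent]\label{thm:loss}
Let $d\geq3$ and let $\M=\J\neq0$ be antisymmetric. There are $c,C,t_0>0$ such that for every $0<\eta\leq2/d$, one can find a probability density $\om^0\leq2$ and solutions $\ux_N$ of \eqref{eq:ode} with the following properties. For all $N$, $|\Fr_N(0)|\leq CN^{-\eta}$. For every $0<t\leq t_0$,
\[
\sup_{0\leq s\leq t}\Fr_N(s)\geq N^{-\eta\exp(-ct)}\qquad\text{for infinitely many }N.
\]
\end{thm}

The second shows that the hypothesis $\Fr_N(0)\to0$ cannot be replaced by weak convergence.

\begin{thm}[Ill-prepared data]\label{thm:ill}
Let $d\geq3$ and let $\M=\J\neq0$ be antisymmetric. There are a compactly supported $\om^0\in\Pc\cap L^\infty$ and solutions of \eqref{eq:ode}, along a sequence $N\to\infty$, such that $\om_N(0)\wto\om^0$, but there is no $T>0$ and no subsequence for which $\om_N(t)\wto\om(t)$ for all $t\in[0,T]$. If $d\geq4$, one can take $\om^0$ smooth and arrange that $\Fr_N(0)\to\delta$ for any prescribed $\delta>0$.
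\end{thm}

\begin{remark}
For $\M=-\mathbf I$ and $m=\|\om^0\|_{L^\infty}$, one has $\|\om(t)\|_{L^\infty}\leq m/(1+mt)$ \cite{SV}. Applying Theorem \ref{thm:main} on the successive intervals where $1+mt$ doubles gives the exponent $(1+mT)^{-C}$. This is a pathwise version, for $d\geq3$, of the modulated-energy bound in \cite{JQWZ}. That paper also controls a Wasserstein distance, which we do not consider.
\end{remark}

\begin{remark}
Two questions are not settled here. Theorem \ref{thm:loss} matches \eqref{eq:main}, up to the constant in the exponential, only for $t\leq t_0$; we do not know the optimal exponent as $t\to\infty$. Also, for $d=3$ our proof of Theorem \ref{thm:ill} gives no uniform bound on the energy, and we do not know whether a counterexample with bounded energy exists in that dimension.
\end{remark}

\subsection{Road map of proofs}
The time derivative of $\Fr_N$ is bounded by a quadratic expression in $\om_N-\om$ with kernel $(u(x)-u(y))\cdot\nabla\g(x-y)$. In \cite{R2,R3,HRS,JQWZ}, the velocity is mollified inside this kernel. The resulting error involves close pairs of particles, and in \cite{R3} these pairs cost a factor $\ln N$.

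We mollify the solution itself, and follow $\Fr_N(\ux_N,\mu)$ for $\mu=\om*\chi_{\ep(t)}$. The density $\mu$ solves \eqref{eq:pde} with a source, which is a mollification commutator of the kind used in \cite{DL,CET}. The quadratic term now contains only a Lipschitz field, so the estimate of \cite{RS} applies. The source is paired \emph{linearly} with $\om_N-\mu$, so close pairs never appear. As in \cite{R2}, the scale $\ep$ depends on time; here it solves $\dot\ep=B\Omega(\ep)$.

For Theorem \ref{thm:loss}, we use the logarithmically large strain of the Bahouri--Chemin cross \cite{BC} to lower the frequency of a small oscillating perturbation. Combining large deformation with an oscillating perturbation is an idea familiar from Bourgain and Li \cite{BL}. We obtain two bounded solutions that separate quickly, and one particle configuration cannot follow both.

For Theorem \ref{thm:ill}, we place the particles on curves whose self-induced motion survives in the limit. For $d\geq4$, the curves are circles and persist by symmetry. For $d=3$, they are nearly vertical chains, whose dynamics resembles that of the vortex filaments in \cite{KMD}. We prove that they are too stiff to follow the vertical shear of the mean field.

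\subsection{Organization of article}
Section \ref{sec:pre} fixes notation and recalls facts about bounded solutions. Section \ref{sec:ME} collects the properties of the modulated energy. Section \ref{sec:key} contains the key estimate, from which the convergence results are deduced in Section \ref{sec:MR}. Theorems \ref{thm:loss} and \ref{thm:ill} are proved in Sections \ref{sec:loss} and \ref{sec:ill}.

\section{Preliminaries}\label{sec:pre}

\subsection{Basic Notation}
We write $X\lesssim Y$ for $X\leq CY$, and $X\sim Y$ if also $Y\lesssim X$. Weak solutions are distributional solutions that are weakly continuous in time. We fix a radial function $0\leq\chi\in C_c^\infty(B(0,1))$ of integral one, and set $\chi_\ep\coloneqq\ep^{-d}\chi(\cdot/\ep)$. The energy norm is
\[
\|f\|_\g^2\coloneqq\int(\g*f)f=(2\pi)^{-d}\int|\xi|^{-2\al}|\hat f(\xi)|^2d\xi.
\]
In the Coulomb case, $\|f\|_\g=\|\nabla\g*f\|_{L^2}$. We write $u_f\coloneqq\M\nabla\g*f$.

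\subsection{Bounded Solutions}
In this subsection, $\g$ is the Coulomb potential. We use the classical potential and Calder\'on--Zygmund estimates (for the latter, see \cite{St})
\begin{align}
\|\g*f\|_{L^\infty}+\|\nabla\g*f\|_{L^\infty}&\lesssim\|f\|_{L^1\cap L^\infty},\label{eq:pot}\\
|u_f(x)-u_f(y)|&\lesssim\|f\|_{L^1\cap L^\infty}|x-y|\ln\frac e{|x-y|},&&|x-y|\leq1,\label{eq:LL}\\
\|\nabla u_f\|_{L^p}&\lesssim p\|f\|_{L^p},&&2\leq p<\infty.\label{eq:CZ}
\end{align}
If $\M=\J$ is antisymmetric, every datum in $L^1\cap L^\infty$, of either sign, generates a unique global solution that is bounded in this space. The solution is transported by the measure-preserving flow of its velocity. This is Yudovich's theorem \cite{Y63}, whose proof does not depend on the dimension (see \cite[Section 1.1]{R3}). We need his stability estimate with a source term.

\begin{lemma}\label{lem:stab}
Let $\M=\J$ be antisymmetric. Let $\om,\tilde\om$ take values in the probability densities bounded by $2$, for $0\leq t\leq T\leq1$. Suppose that $\om$ solves \eqref{eq:pde} and that $\p_t\tilde\om+\dv(u_{\tilde\om}\tilde\om)=\dv R$. If $\|\tilde\om(0)-\om(0)\|_\g\leq\tau$ and $\sup_t\|R(t)\|_{L^2}\leq\tau$ with $\tau>0$ sufficiently small, then
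\[
\|\tilde\om(t)-\om(t)\|_\g\leq2\tau^{\exp(-Ct)},\qquad C=C(d,\J).
\]
\end{lemma}

\begin{proof}
Let $h=\g*(\tilde\om-\om)$. Since $\dv u=0$ and $\J\nabla h\cdot\nabla h=0$,
\[
\frac12\frac d{dt}\|\nabla h\|_{L^2}^2=\int\nabla u:\nabla h\otimes\nabla h-\int R\cdot\nabla h.
\]
By H\"older's inequality, \eqref{eq:pot}, and \eqref{eq:CZ}, the function $Z=\|\nabla h\|_{L^2}^2+\tau^2$ satisfies $\dot Z\lesssim pZ^{1-1/p}+Z$ for all $p\geq2$. While $Z\leq e^{-2}$, we may take $p=\ln(1/Z)$. This gives $\dot Z\leq CZ\ln(1/Z)$, and hence $Z(t)\leq(2\tau^2)^{\exp(-Ct)}$. For small $\tau$, this bound stays below $e^{-2}$ on $[0,1]$.
\end{proof}

\section{The Modulated Energy}\label{sec:ME}
In this section and the next, $\g$, $\al$, and $q$ are as in Theorem \ref{thm:osg}, and constants depend only on $d,\al,q$.

\subsection{Setup}
We truncate the potential by removing small scales from an integral representation, in the spirit of \cite{HRS0}. With $G_\tau$ the heat kernel and $\la>0$, write $\g=\g_\la+\f_\la$, where
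\[
\g_\la\coloneqq\frac1{\Gamma(\al)}\int_{\la^2}^\infty\tau^{\al-1}G_\tau\,d\tau,\qquad
\f_\la\coloneqq\frac1{\Gamma(\al)}\int_0^{\la^2}\tau^{\al-1}G_\tau\,d\tau.
\]
Then $\f_\la\geq0$ and $0\leq\hat\g_\la\leq\hat\g$. Since $\|G_\tau*f\|_{L^\infty}\lesssim\tau^{-d/(2q)}\|f\|_{L^q}$, we have
\begin{equation}\label{eq:trunc}
\g_\la(0)\lesssim\la^{2\al-d},\qquad\|\f_\la*f\|_{L^\infty}\lesssim\la^{2\al-\frac dq}\|f\|_{L^q}.
\end{equation}
The Hilbert norm $\|\cdot\|_{\g_\la}$, defined like $\|\cdot\|_\g$, is finite on all finite measures and is dominated by $\|\cdot\|_\g$. Unless stated otherwise,
\[
\la\coloneqq N^{-1/d},\qquad e_N\coloneqq\la^{2\al-\frac dq}=N^{\frac1q-\frac{2\al}d}.
\]

\subsection{Coerciveness of the Energy}
The next lemma says that $\Fr_N$ behaves like a squared distance, up to errors of size $e_N$.

\begin{lemma}\label{lem:static}
Let $\mu,\nu\in\Pc$ have $L^q$ norms at most $m$, where $m\geq1$, and let $f\in L^1\cap L^q$. Then for every configuration of distinct points,
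\begin{align}
\|\om_N-\mu\|_{\g_\la}^2&\leq\Fr_N(\ux_N,\mu)+Cme_N,\label{eq:coer}\\
\Big|\int\g*f\,d(\om_N-\mu)\Big|&\leq\|f\|_\g\|\om_N-\mu\|_{\g_\la}+Ce_N\|f\|_{L^q},\label{eq:lin}\\
\Fr_N(\ux_N,\nu)&\leq2\Fr_N(\ux_N,\mu)+2\|\mu-\nu\|_\g^2+Cme_N,\label{eq:tri1}\\
\|\mu-\nu\|_\g^2&\leq2\Fr_N(\ux_N,\mu)+2\Fr_N(\ux_N,\nu)+Cme_N.\label{eq:tri2}
\end{align}
In particular, $\Fr_N(\ux_N,\mu)\geq-Cme_N$.
\end{lemma}

\begin{proof}
Splitting the kernel gives
\[
\Fr_N(\ux_N,\mu)=\|\om_N-\mu\|_{\g_\la}^2-\frac{\g_\la(0)}N-2\int\f_\la*\mu\,d\om_N+\frac1{N^2}\sum_{i\neq j}\f_\la(x_i-x_j)+\int\f_\la*\mu\,d\mu.
\]
The last two terms are nonnegative, and $\g_\la(0)/N\lesssim\la^{2\al}\leq e_N$. So \eqref{eq:coer} follows from \eqref{eq:trunc}. For \eqref{eq:lin}, apply the Cauchy--Schwarz inequality to the part with $\g_\la$, and \eqref{eq:trunc} to the part with $\f_\la$. Inserting these two bounds in
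\[
\Fr_N(\ux_N,\nu)=\Fr_N(\ux_N,\mu)+2\int\g*(\mu-\nu)\,d(\om_N-\mu)+\|\mu-\nu\|_\g^2
\]
gives \eqref{eq:tri1}. Finally, $\|\mu-\nu\|_\g^2\leq\|\mu-\nu\|_{\g_\la}^2+Cme_N$ by \eqref{eq:trunc}. The triangle inequality and \eqref{eq:coer} then give \eqref{eq:tri2}.
\end{proof}

If the $x_i$ are independent with law $\mu$, then expanding \eqref{eq:ME} gives
\begin{equation}\label{eq:iid}
\E\,\Fr_N(\ux_N,\mu)=-\frac1N\|\mu\|_\g^2<0.
\end{equation}

\subsection{Time Derivative}
For a Lipschitz vector field $v$, define
\[
\mathfrak A_N(\ux_N,\mu,v)\coloneqq\iint_{x\neq y}(v(x)-v(y))\cdot\nabla\g(x-y)\,d(\om_N-\mu)(x)\,d(\om_N-\mu)(y).
\]
We quote the sharp commutator estimate from \cite[Theorem 1.1]{RS}; see also \cite[Theorem 1.1]{HRS}. The condition $N\|\mu\|_{L^\infty}>1$ imposed in \cite{RS} can be dropped, since both sides have the same homogeneity under dilations.

\begin{prop}[Rosenzweig--Serfaty]\label{prop:RS}
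There is $C_*=C_*(d,\al)$ such that for all $\mu\in\Pc\cap L^\infty$, all Lipschitz $v$, and all configurations of distinct points,
\[
|\mathfrak A_N(\ux_N,\mu,v)|\leq C_*\|\nabla v\|_{L^\infty}\Big(\Fr_N(\ux_N,\mu)+C_*\|\mu\|_{L^\infty}^{1-\frac{2\al}d}N^{-\frac{2\al}d}\Big).
\]
\end{prop}

The following is the computation of \cite{Ser}, with a source term added.

\begin{lemma}\label{lem:deriv}
Let $t\mapsto\mu(t)\in\Pc$ be Lipschitz with values in $W^{k,1}$ for every $k$. Let $v=u_\mu$ and $f=\p_t\mu+\dv(v\mu)$. If $\ux_N$ solves \eqref{eq:ode}, then $\Fr_N(\ux_N,\mu)$ is locally Lipschitz in time, and almost everywhere
\[
\frac d{dt}\Fr_N(\ux_N,\mu)\leq\mathfrak A_N(\ux_N,\mu,v)-2\int\g*f\,d(\om_N-\mu).
\]
\end{lemma}

\begin{proof}
Set $E_i=\frac1N\sum_{j\neq i}\nabla\g(x_i-x_j)-\nabla\g*\mu(x_i)$, so that $\dot x_i=v(x_i)+\M E_i$. Since $\mu$ is smooth, we may differentiate term by term:
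\begin{align*}
\frac d{dt}\Fr_N(\ux_N,\mu)&=\frac2N\sum_iE_i\cdot\dot x_i-2\int\g*\p_t\mu\,d(\om_N-\mu)\\
&\leq\frac2N\sum_iE_i\cdot v(x_i)+2\int\g*\dv(v\mu)\,d(\om_N-\mu)-2\int\g*f\,d(\om_N-\mu).
\end{align*}
The first two terms add up to $\mathfrak A_N(\ux_N,\mu,v)$. This follows by symmetrizing the double sum and using the identities
\[
\int(v(x)-v(y))\cdot\nabla\g(x-y)\,d\mu(y)=\big(v\cdot\nabla\g*\mu-\g*\dv(v\mu)\big)(x)
\]
and $\int v\cdot\nabla\g*\mu\,d\mu=-\int\g*\dv(v\mu)\,d\mu$.
\end{proof}

\section{Key Proposition}\label{sec:key}

\begin{prop}\label{prop:key}
In the setting of Theorem \ref{thm:osg}, define $\ep$ by \eqref{eq:eps} with $B\coloneqq\max\{2,C_*\|\nabla\chi\|_{L^1}/\al\}$, and let $\mu(t)\coloneqq\om(t)*\chi_{\ep(t)}$. Then
\[
\Fr_N(\ux_N(t),\mu(t))\lesssim m^2\ep(t)^{2\al},\qquad0\leq t\leq T.
\]
\end{prop}

Since $\Omega$ is continuous and grows at most linearly, $\ep$ is defined for all $t\geq0$ and solves $\dot\ep=B\Omega(\ep)$. Throughout the proof, we use
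\begin{equation}\label{eq:basic}
\la^{2\al}\leq e_N\leq\ep^{2\al},\qquad\|\om\|_{L^2}\leq m,\qquad\|\mu\|_{L^q}\leq m.
\end{equation}

\subsection{Step 1: Mollification}
The bound $|1-\hat\chi(\ep\xi)|\leq2|\ep\xi|^\al$ gives
\begin{equation}\label{eq:close}
\|\om-\mu\|_\g\leq2m\ep^\al.
\end{equation}
The velocity of $\mu$ is $v\coloneqq u_\mu=u*\chi_\ep$. Since $\int\chi_\ep=1$ and $\int\nabla\chi_\ep=0$,
\begin{equation}\label{eq:v}
\|v-u\|_{L^\infty}\leq\Omega(\ep),\qquad\|\nabla v\|_{L^\infty}\leq\|\nabla\chi\|_{L^1}\frac{\Omega(\ep)}\ep\leq\frac\al{C_*}\frac{\dot\ep}\ep.
\end{equation}
From $\p_\ep\chi_\ep=-\dv(\frac x\ep\chi_\ep)$ and \eqref{eq:pde}, we obtain
\[
\p_t\mu=-\dv\Big((u\om)*\chi_\ep+\dot\ep\,\om*\big(\tfrac x\ep\chi_\ep\big)\Big).
\]
So $\mu$ has the regularity required in Lemma \ref{lem:deriv}, and $\p_t\mu+\dv(v\mu)=f\coloneqq\dv R$, where
\[
R(x)\coloneqq\int\Big(v(x)-u(y)-\dot\ep\,\frac{x-y}\ep\Big)\chi_\ep(x-y)\,\om(y)\,dy.
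\]
For $|x-y|\leq\ep$, the expression in parentheses has length at most $2\Omega(\ep)+\dot\ep\leq2\dot\ep$, and its gradient in $x$ is $O(\dot\ep/\ep)$, by \eqref{eq:v}. Young's inequality therefore gives $\|R\|_{L^p}+\ep\|f\|_{L^p}\lesssim\dot\ep\|\om\|_{L^p}$ for $1\leq p\leq q$. By H\"older's inequality in frequency, $\|f\|_\g\leq\|R\|_{L^2}^\al\|f\|_{L^2}^{1-\al}$. Hence
\begin{equation}\label{eq:source}
\|f\|_\g\lesssim m\dot\ep\,\ep^{\al-1},\qquad\|f\|_{L^q}\lesssim m\dot\ep\,\ep^{-1}.
\end{equation}

\subsection{Step 2: Differential Inequality}
Since $\ep\geq\la$, we have $\|\mu\|_{L^\infty}\lesssim m\la^{-d/q}$. As $m\la^{-d/q}\geq1$, the additive error in Proposition \ref{prop:RS} is $O(me_N)$. Define $Y>0$ by
\[
Y^2\coloneqq\Fr_N(\ux_N,\mu)+C_1m^2\ep^{2\al}.
\]
If $C_1$ is large enough, then \eqref{eq:coer}, Proposition \ref{prop:RS}, \eqref{eq:basic}, and \eqref{eq:v} give
\[
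\|\om_N-\mu\|_{\g_\la}^2+m^2\ep^{2\al}\leq Y^2,\qquad|\mathfrak A_N(\ux_N,\mu,v)|\leq\al\frac{\dot\ep}\ep Y^2.
\]
By \eqref{eq:lin} and \eqref{eq:source},
\[
\Big|\int\g*f\,d(\om_N-\mu)\Big|\lesssim m\dot\ep\,\ep^{\al-1}Y+m\dot\ep\,\ep^{2\al-1}\lesssim m\dot\ep\,\ep^{\al-1}Y.
\]
The derivative of $C_1m^2\ep^{2\al}$ obeys the same bound. We apply Lemma \ref{lem:deriv} and divide by $2Y$ to obtain
\begin{equation}\label{eq:Y}
\dot Y\leq\frac\al2\frac{\dot\ep}\ep Y+Cm\dot\ep\,\ep^{\al-1}.
\end{equation}

\subsection{Step 3: Conclusion}
Inequality \eqref{eq:Y} says that $\frac d{dt}(\ep^{-\al/2}Y)\leq Cm\frac d{dt}\ep^{\al/2}$, with a new constant. Therefore
\[
Y(t)\leq\Big(\frac{\ep(t)}{\ep(0)}\Big)^{\al/2}Y(0)+Cm\ep(t)^\al.
\]
By \eqref{eq:tri1}, \eqref{eq:close}, and the choice of $\ep(0)$, we have $Y(0)\lesssim m\ep(0)^\al$. Since $\ep$ is increasing, $Y(t)\lesssim m\ep(t)^\al$. This proves Proposition \ref{prop:key}.\qed

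\section{Proof of Main Results}\label{sec:MR}

\subsection{Proof of Theorem \ref{thm:osg}}
The upper bound for $\Fr_N(t)$ follows from Proposition \ref{prop:key}, \eqref{eq:tri1}, and \eqref{eq:close}. The lower bound follows from \eqref{eq:coer} and \eqref{eq:basic}. If $\Fr_N(0)\to0$, then $\ep(0)\to0$. When $\int_0^1dr/\Omega(r)=\infty$, this forces $\ep(T)\to0$.\qed

\subsection{Proof of Theorem \ref{thm:main}}
The change of variables
\[
x_i(t)\mapsto m^{1/d}x_i(t/m),\qquad\om(t,x)\mapsto m^{-1}\om(t/m,m^{-1/d}x)
\]
preserves both equations and multiplies $\Fr_N$ by $m^{2/d-1}$. So we may assume that $m=1$. By \eqref{eq:pot} and \eqref{eq:LL}, Theorem \ref{thm:osg} applies with $\al=1$, $q=\infty$, and
\[
\Omega(r)=Lr\ln(e/r)\quad(r\leq1),\qquad\Omega(r)=L\quad(r\geq1),
\]
where $L=L(d,\M)$. Here $\ep(0)^2=\Ec_N(0)$. Fix $t$, and let $a=e^{-BLt}$.

If $\ep(0)^a\leq1/e$, then solving \eqref{eq:eps} gives $\ep(t)=e(\ep(0)/e)^a\leq e\,\ep(0)^a$, and \eqref{eq:main} follows from \eqref{eq:osg}. Otherwise, $\Ec_N(0)^a\geq e^{-2}$. Since the particle energy does not increase,
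\[
\Fr_N(t)\leq\Fr_N(0)+2\|\g*\om^0\|_{L^\infty}+\|\g*\om(t)\|_{L^\infty}.
\]
With \eqref{eq:pot} and \eqref{eq:coer}, this gives $\Ec_N(t)\lesssim1+\Ec_N(0)$, which implies \eqref{eq:main} in this case as well.\qed

\subsection{Proof of Corollary \ref{cor:main}}
For $\al=1$, we have $\hat\g_\la(\xi)=|\xi|^{-2}e^{-\la^2|\xi|^2}$. So the frequencies $|\xi|\leq1/\la$ contribute at most $C\|\om_N-\om\|_{\g_\la}^2$ to the left side of \eqref{eq:Hs}. Since $|\hat\om_N-\hat\om|\leq2$, the other frequencies contribute at most $C\la^{-2s-d}$. Now \eqref{eq:Hs} follows from \eqref{eq:coer}. Weak-* convergence follows because $H^{-s}$ is dense in $C_0(\R^d)$.

For independent initial positions, rescale to $m=1$. By Lemma \ref{lem:static}, $|\Fr_N(0)|\leq\Fr_N(0)+CN^{-2/d}$. Hence $\E\,\Ec_N(0)\lesssim N^{-2/d}$ by \eqref{eq:iid}, and we conclude by \eqref{eq:main} and Jensen's inequality.\qed

\subsection{Proof of Corollary \ref{cor:yud}}
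The velocity is bounded because $\om$ is bounded in $L^1\cap L^{2d}$. The constant in Morrey's inequality is uniform for $p\geq2d$. So by \eqref{eq:CZ}, $u$ has the concave modulus
\[
\Omega(r)=C\inf_{p\geq2d}p\,\Theta(p)\,r^{1-d/p}.
\]
Taking $p=\ln(1/r)$ gives $\Omega(r)\lesssim r\ln(1/r)\Theta(\ln(1/r))$ for small $r$. Thus $\int_0^1dr/\Omega(r)=\infty$, and Theorem \ref{thm:osg} applies with $q=2d$.\qed

\section{Loss of Exponent}\label{sec:loss}
From now on, $\g$ is the Coulomb potential and $\M=\J\neq0$ is antisymmetric. Choose orthonormal coordinates $x=(x_1,x_2,y)\in\R^2\times\R^{d-2}$ and rescale time so that $\J x=(-x_2,x_1,\J'y)$.

All densities in this section are radial in $y$. For such a density, $\om\J'\nabla_y\g*\om$ is a function radial in $y$ times the field $\J'y$, so it is divergence free. The solution of \eqref{eq:pde} with $\J'=0$ remains radial in $y$ by uniqueness, and is therefore also the solution for any $\J'$. Hence we may assume $\J'=0$ when constructing solutions of \eqref{eq:pde}.

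Let $P$ be the rotation by $\pi/2$ in $(x_1,x_2)$. Let $\mathcal C$ be the set of probability densities that are bounded by $2$, radial in $y$, invariant under $P$, and equal to $1$ near the origin.

\begin{prop}\label{prop:pair}
There are $c_1,t_0>0$, depending only on $d$, with the following property. Given $\bar\om^0\in\mathcal C$, for all sufficiently small $\delta>0$ there are $\om_1^0,\om_2^0\in\mathcal C$ whose solutions satisfy
\[
\|\om_1^0-\om_2^0\|_\g\lesssim_d\delta,\qquad\|\om_1(t)-\om_2(t)\|_\g\gtrsim_d\delta^{1-c_1t}\quad(0\leq t\leq t_0).
\]
Moreover, $\om_1^0,\om_2^0\to\bar\om^0$ in $L^1$ as $\delta\to0$.
\end{prop}

We prove this in three steps, with a small parameter $\ep$. We say that $f$ has \emph{residual} $R$ if $\p_tf+\dv(u_ff)=\dv R$.

\subsection{Step 1: Strain}
Let $\theta$ be the solution of \eqref{eq:pde} with the signed datum
\[
\theta^0=-\operatorname{sgn}(x_1x_2)1_{\ep<|x|<1}.
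\]
By uniqueness, $\theta$ is odd in $x_1$, odd in $x_2$, and radial in $y$. So its flow fixes the origin and preserves the signs of $x_1$ and $x_2$. In particular, $x_1x_2\theta\leq0$. By \eqref{eq:LL}, along a trajectory in the unit ball, $\ln(e/|x|)$ changes by at most a factor $e^{Ct}$. Thus, if $t_0=t_0(d)\leq1$ and $\ep$ are small, then for $t\leq t_0$,
\[
\theta(t)=0\ \text{ outside }\{\ep^2\leq|x|\leq2\},\qquad\theta(t)=-\operatorname{sgn}(x_1x_2)\ \text{ on }\{\ep^{1/2}<|x|<\tfrac12\}.
\]
By oddness, $\nabla u_\theta(t,0)=S(t)\coloneqq\sigma(t)\operatorname{diag}(1,-1,0,\dots,0)$, where
\[
\sigma(t)=-d(d-2)c_d\int\frac{x_1x_2}{|x|^{d+2}}\,\theta(t,x)\,dx\sim\ln\frac1\ep.
\]
Set $A(t)\coloneqq\exp\int_0^t\sigma$. After decreasing $t_0$,
\begin{equation}\label{eq:A}
\ep^{-ct}\leq A(t)\leq\ep^{-1/2},\qquad0\leq t\leq t_0.
\end{equation}
Since $|\nabla^3\g(x)|\lesssim|x|^{-d-1}$ and $\theta$ vanishes on $B(0,\ep^2)$, we also have
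\begin{equation}\label{eq:taylor}
|u_\theta(t,x)-S(t)x|\lesssim\ep^{-2}|x|^2,\qquad|x|\leq\ep^2/2.
\end{equation}

\subsection{Step 2: Perturbation}
The function
\[
\beta(t,x)\coloneqq\ep\,(\p_1\chi)\Big(\frac{x_1}{A(t)\ep^5},\frac{A(t)x_2}{\ep^4},\frac y{\ep^4}\Big)
\]
solves $\p_t\beta+\dv(\beta Sx)=0$. It has mean zero and is supported in $B(0,\ep^4)$. Moreover, $\|\beta\|_{L^1}\sim\ep^{4d+2}$ and $\|\beta\|_{L^2}\sim\ep^{2d+3/2}$.

Let $\ell_1=A\ep^5$, $\ell_2=\ep^4/A$, and $\ell_3=\dots=\ell_d=\ep^4$. By \eqref{eq:A}, $\ell_1$ is the smallest of these lengths. So $\sum_i\xi_i^2/\ell_i^2$ lies between $\xi_1^2/\ell_1^2$ and $|\xi|^2/\ell_1^2$, and
\begin{equation}\label{eq:beta}
\|\beta\|_\g^2\sim\ep^{4d+3}\int\frac{\xi_1^2|\hat\chi(\xi)|^2}{\sum_i\xi_i^2/\ell_i^2}\,d\xi\sim A^2\ep^{4d+13}.
\end{equation}
The sum $\theta+\beta$ is bounded by $1$ in absolute value and has residual
\[
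R=(u_\theta-Sx)\beta+u_\beta\theta+u_\beta\beta.
\]
We estimate the three terms in $L^2$. The first is $O(\ep^{2d+15/2})$ by \eqref{eq:taylor}. The second is $O(\ep^{3d+4})$, because $|u_\beta(x)|\lesssim\|\beta\|_{L^1}|x|^{1-d}$ for $|x|\geq\ep^2$. The third is $O(\ep\|\beta\|_\g)=O(\ep^{2d+7})$ by \eqref{eq:A} and \eqref{eq:beta}. Since $d\geq3$,
\begin{equation}\label{eq:res}
\|R\|_{L^2}\lesssim\ep^{2d+7}.
\end{equation}

\subsection{Step 3: Insertion}
Let $\bar\om$ be the solution with datum $\bar\om^0$, and let $\bar u$ be its velocity. By symmetry, $\bar u(t,0)=0$. So \eqref{eq:LL} gives an $r_0>0$ such that $\bar\om(t)=1$ on $B(0,r_0)$ for $t\leq1$. On this ball, $\g*\bar\om+|x|^2/(2d)$ is harmonic and bounded. Its Hessian at the origin commutes with $P$. Hence
\[
\bar u(t,x)=\varpi(t)\J x+O(|x|^2),\qquad|x|\leq r_0/2,
\]
for a bounded scalar function $\varpi$. Let $Q(t)\coloneqq\exp(\J\int_0^t\varpi)$, and set
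\[
\rho\coloneqq\ep^{3(2d+7)},\qquad\delta\coloneqq\rho^{1+\frac d2}\ep^{2d+\frac{13}2}.
\]
Thus $\delta$ is a positive power of $\ep$ that depends only on $d$.

Let $f$ be either $\theta$ or $\theta+\beta$. We insert four small copies of $f$ in $\bar\om$:
\[
f^k(t,x)\coloneqq f\Big(t,\frac{P^{-k}Q(t)^{-1}x-\rho^{2/3}e_1}\rho\Big),\qquad\tilde\om\coloneqq\bar\om+\sum_{k=0}^3f^k.
\]
Each copy has mean zero and is supported in a ball of radius $2\rho$. These balls lie at distance $\sim\rho^{2/3}$ from each other and from the origin. So $\tilde\om(t)\in\mathcal C$ and $\|\tilde\om(0)-\bar\om^0\|_{L^1}\lesssim\rho^d$. By scaling and \eqref{eq:res},
\[
\p_tf^k+\dv\big((\varpi\J x+u_{f^k})f^k\big)=\dv R^k,\qquad\|R^k\|_{L^2}\lesssim\rho^{\frac43+\frac d2}.
\]
Since $\dv u_{f^k}=0$, the density $\tilde\om$ has residual
\[
\sum_kR^k+\sum_k(\bar u-\varpi\J x)f^k+\sum_{k\neq l}u_{f^k}f^l+\sum_k(\bar\om-1)u_{f^k}.
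\]
At distance $r$ from the support of $f^k$, we have $|u_{f^k}|\lesssim\rho^dr^{1-d}$. So the last three sums have $L^2$ norms $O(\rho^{4/3+d/2})$, $O(\rho^{(d+2)/3+d/2})$, and $O(\rho^d)$, with constants depending on $\bar\om^0$. The whole residual is therefore $O(\rho^{4/3+d/2})=O(\ep^{1/2}\delta)$, which is at most $\ep^{1/3}\delta$ for small $\ep$.

By Lemma \ref{lem:stab}, the exact solution $\om$ with datum $\tilde\om(0)$ satisfies
\[
\|\om(t)-\tilde\om(t)\|_\g\leq2(\ep^{1/3}\delta)^{\exp(-Ct)}\leq2\ep^{1/4}\delta,\qquad t\leq t_0,
\]
after $t_0$ is decreased once more, depending only on $d$.

Let $\om_1,\om_2$ be the exact solutions obtained from the two choices of $f$. The corresponding approximate solutions differ by four copies of $\beta$. By \eqref{eq:beta}, each copy has energy norm $\sim A\delta$. The interaction energy of two different copies is $O(\rho^{2d}\ep^{8d+4}\rho^{-2(d-2)/3})=o(\delta^2)$. Consequently,
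\[
\|\om_1(t)-\om_2(t)\|_\g\sim_dA(t)\delta,
\]
and Proposition \ref{prop:pair} follows from \eqref{eq:A}.\qed

\subsection{Proof of Theorem \ref{thm:loss}}
Let $\mathcal X$ be the closure of $\mathcal C$ in $L^1$, and let $C_2=C_2(d)$ be large. For $0<t\leq t_0$ and $N_0\geq1$, let $\mathcal U(t,N_0)$ be the set of $\om^0\in\mathcal X$ for which some solution of \eqref{eq:ode} with $N\geq N_0$ satisfies
\begin{equation}\label{eq:witness}
|\Fr_N(0)|<C_2N^{-\eta},\qquad\Fr_N(t)>N^{-\eta(1-c_1t/2)}.
\end{equation}

This set is open in $\mathcal X$. Indeed, convergence of the data in $\mathcal X$ implies convergence in $\|\cdot\|_\g$ by \eqref{eq:pot}, and this persists at time $t$ by Lemma \ref{lem:stab}. For every $\la>0$,
\[
\|\g*f\|_{L^\infty}\leq\g_\la(0)^{1/2}\|f\|_\g+C\la^2\|f\|_{L^\infty},
\]
so the potentials converge uniformly. Hence the modulated energy of a fixed configuration converges.

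The set is also dense. Given $\bar\om^0\in\mathcal C$ and a large $N$, apply Proposition \ref{prop:pair} with $\delta=N^{-\eta/2}$. By \eqref{eq:iid}, we can choose $\ux_N(0)$ with $\Fr_N(\ux_N(0),\om_1^0)\leq0$. We use Lemma \ref{lem:static} with $q=\infty$, so that $e_N=N^{-2/d}\leq N^{-\eta}$. By \eqref{eq:coer} and \eqref{eq:tri1}, the first inequality in \eqref{eq:witness} holds for both $\om_1^0$ and $\om_2^0$. By \eqref{eq:tri2},
\[
\max_{j=1,2}\Fr_N(\ux_N(t),\om_j(t))\geq cN^{-\eta(1-c_1t)}-CN^{-2/d}.
\]
So for large $N$, one of $\om_1^0,\om_2^0$ belongs to $\mathcal U(t,N_0)$.

By Baire's theorem, some $\om^0$ belongs to $\mathcal U(2^{-k}t_0,N_0)$ for all $k\geq0$ and $N_0\geq1$. List the times $2^{-k}t_0$ so that each occurs infinitely often, and choose for them solutions satisfying \eqref{eq:witness} with strictly increasing $N$. For all other $N$, choose data with $\Fr_N(0)\leq0$. For $t\leq t_0$, the interval $(t/2,t]$ contains one of the listed times. Since $1-ct\leq e^{-ct}$, the theorem follows with $c=c_1/4$.\qed

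\section{Ill-Prepared Data}\label{sec:ill}

\subsection{Proof of Theorem \ref{thm:ill} for $d\geq4$}
Choose orthonormal coordinates $x=(z,y)\in\C^2\times\R^{d-4}$ such that $\J x=(i\mathsf az_1,i\mathsf bz_2,\J''y)$ with $\mathsf a>0\geq\mathsf b$. The rotations $T_\vartheta(z,y)\coloneqq(e^{i\vartheta}z,y)$ commute with $\J$. Let $V(x)\coloneqq|z|^{2-d}$.

Take a probability density $\om^0\in C_c^\infty(\{z\neq0\})$ that is invariant under every $T_\vartheta$ but not under rotations of $z_1$ alone. An example is a bump function of $(|z|,y)$ times $2+\operatorname{Re}(z_1\bar z_2)/|z|^2$. Since $\mathsf a\neq\mathsf b$, the function $\dv(\om^0\J\nabla V)=\J\nabla V\cdot\nabla\om^0$ is not identically zero. So we can fix $\phi\in C_c^\infty(\{z\neq0\})$ with
\begin{equation}\label{eq:drift}
\int\nabla\phi\cdot\J\nabla V\,d\om^0\neq0.
\end{equation}

\emph{The configurations.} Let $\kappa\coloneqq\delta/\int V\,d\om^0$. We use $N=Kn$ particles forming $K$ orbits of $T_{2\pi/n}$. By uniqueness, they keep this form for all times. Set
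\[
\kappa_N\coloneqq\frac{c_d}{Kn}\sum_{k=1}^{n-1}|1-e^{2\pi ik/n}|^{2-d}.
\]
The sum is $\gtrsim n^{d-2}\geq n^2$, so we can choose $K=K(n)\to\infty$ with $\kappa_N\to\kappa$. Using $\operatorname{Re}(1-e^{i\vartheta})=\frac12|1-e^{i\vartheta}|^2$, we find
\begin{equation}\label{eq:self}
\frac1N\sum_{k=1}^{n-1}\g(x-T_{2\pi k/n}x)=\kappa_NV(x),\qquad\frac1N\sum_{k=1}^{n-1}(\nabla\g)(x-T_{2\pi k/n}x)=\frac{\kappa_N}2\nabla V(x).
\end{equation}
Let $\pi_N\coloneqq N^{-2}\sum\delta_{(x_i,x_j)}$, where the sum runs over pairs in different orbits. It differs from $\om_N\otimes\om_N$ by a measure of mass $1/K$. Put $I_N\coloneqq\int\g(x-x')\,d\pi_N$ and $I\coloneqq\|\om^0\|_\g^2=\|\om(t)\|_\g^2$.

Generate the initial orbits from the first $K$ terms of an independent sequence with law $\om^0$. Almost surely, the particles are distinct and $\om_N(0)\wto\om^0$, since averaging over rotations does not increase the bounded-Lipschitz distance to $\om^0$. Also, $\E I_N(0)=(1-1/K)I$. By Fatou's lemma, we can fix a realization and a subsequence with $\lim I_N(0)\leq I$. Lower semicontinuity forces equality. By \eqref{eq:self}, $\Fr_N(0)\to\kappa\int V\,d\om^0=\delta$.

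\emph{Failure of convergence.} Suppose that along a subsequence, $\om_N(t)\wto\om(t)$ for all $t\in[0,T]$. Decrease $T$ so that $\om(t)$ stays supported in a compact subset of $\{z\neq0\}$. The energy $I_N+\kappa_N\int V\,d\om_N$ is conserved, and $V$ is lower semicontinuous. So $I_N$ is uniformly bounded, and
\[
\limsup_{N\to\infty}I_N(t)\leq I+\kappa\int V\,d(\om^0-\om(t))\leq I+Ct.
\]
Let $k_\phi(x,x')\coloneqq(\nabla\phi(x)-\nabla\phi(x'))\cdot\J\nabla\g(x-x')$. For large $C_\phi$, the two kernels $C_\phi\g(x-x')\pm k_\phi(x,x')$, extended by zero on the diagonal, are nonnegative and lower semicontinuous. Since $\pi_N(t)\wto\om(t)\otimes\om(t)$, it follows that
\[
\limsup_{N\to\infty}\Big|\int k_\phi\,d\big(\pi_N(t)-\om(t)\otimes\om(t)\big)\Big|\leq C_\phi\Big(\limsup_{N\to\infty}I_N(t)-I\Big)\lesssim t.
\]
By \eqref{eq:self} and \eqref{eq:pde},
\[
\frac d{dt}\int\phi\,d(\om_N-\om)=\frac{\kappa_N}2\int\nabla\phi\cdot\J\nabla V\,d\om_N+\frac12\int k_\phi\,d(\pi_N-\om\otimes\om).
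\]
Integrate over $[0,t]$ and let $N\to\infty$, using the reverse Fatou lemma for the last term. We obtain
\[
\int_0^t\int\nabla\phi\cdot\J\nabla V\,d\om(s)\,ds=O(t^2).
\]
Dividing by $t$ and letting $t\to0$ contradicts \eqref{eq:drift}.\qed

\subsection{Proof of Theorem \ref{thm:ill} for $d=3$}
Write $x=(w,z)\in\C\times\R$, with coordinates such that $\J x=(-i\mathsf aw,0)$ and $\mathsf a>0$. The height $z$ of each particle is constant. The next proposition, proved below, provides solutions made of nearly rigid vertical chains.

\begin{prop}\label{prop:rods}
Let $w_1,\dots,w_K\in\C$ be distinct. For all large $n$, the system \eqref{eq:ode} with $N=Kn$ has a solution $x_{a,k}(t)=(\ga_{a,k}(t),k/n)$, where $1\leq a\leq K$ and $1\leq k\leq n$, such that $\frac1n\sum_k\ga_{a,k}(0)=w_a$ and
\[
\lim_{n\to\infty}\ \sup_{0\leq t\leq1}\ \max_{a,k,l}|\ga_{a,k}(t)-\ga_{a,l}(t)|=0.
\]
\end{prop}

Let $\rho_\pm\geq0$ be smooth functions on $\C$ of mass $1/2$, supported in $B(\pm1,1/2)$. Put $\om^0\coloneqq(\rho_++\rho_-)(w)1_{[0,1]}(z)$. For each $K$, choose $K$ distinct points in $\C$ so that their empirical measures tend to $\rho_++\rho_-$. Then choose $n\geq K$ so large that the supremum in Proposition \ref{prop:rods} is at most $1/K$. We have $\om_N(0)\wto\om^0$. Moreover, for all test functions $\phi,\zeta$ with $\int_0^1\zeta=0$,
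\begin{equation}\label{eq:prod}
\int\phi(w)\zeta(z)\,d\om_N(t)\to0,\qquad0\leq t\leq1.
\end{equation}

Take $\phi=\operatorname{Im}w$ near $\supp\rho_+$ and $\phi=0$ near $\supp\rho_-$. The $C^1$ function $\Phi(t)\coloneqq\int\phi\zeta\,d\om(t)$ satisfies $\Phi(0)=0$ and $\Phi'(0)=\int_0^1\zeta b$, where
\[
b(z)=\frac{\mathsf a}{4\pi}\iint\rho_+(w)\rho_-(w')\int_0^1\frac{\operatorname{Re}(w-w')}{(|w-w'|^2+(z-z')^2)^{3/2}}\,dz'\,dw\,dw'.
\]
Here the interaction of $\rho_+$ with itself cancels by antisymmetry. Since $\operatorname{Re}(w-w')>0$, we have $b(1/2)>b(0)$. So we can choose $\zeta$ with $\Phi'(0)\neq0$. By \eqref{eq:prod}, for every small $t>0$, no subsequence of $\om_N(t)$ converges to $\om(t)$.\qed

\subsection{A Discrete Elliptic Estimate}
We identify $\C$ with $\R^2$, and a dot denotes the real inner product. For $f,h\in\C^n$, let $\langle f,h\rangle\coloneqq\frac1n\sum_kf_k\cdot h_k$, with norm $\|\cdot\|$. Let $\bar f$ be the mean of $f$, and let $\osc f\coloneqq\max_{k,l}|f_k-f_l|$. Set $\Lambda\coloneqq\ln n$. For $1\leq j\leq n-1$ and $1\leq k\leq n-j$, define the difference quotients $D_jf(k)\coloneqq\frac nj(f_{k+j}-f_k)$. For an array $F=(F_j(k))$ with these indices, define
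\[
\Sc[F]\coloneqq\frac1n\sum_{j=1}^{n-1}\frac1j\sum_{k=1}^{n-j}F_j(k).
\]
Note that $\Sc[1]\leq1+\Lambda$. We put $\Qc(f)\coloneqq\Sc[|Df|^2]$ and $[f]\coloneqq\max|Df|$, so that $\osc f\leq[f]$.

Let $s_k\coloneqq D_1f(k)$, with $s_0=s_n=0$, and let $f''_k\coloneqq n(s_k-s_{k-1})$ for $1\leq k\leq n$. Then $D_jf(k)$ is the mean of $s$ over $\{k,\dots,k+j-1\}$. For $1\leq k\leq n-j+1$, let $E_jf(k)$ be the mean of $f''$ over the same set. One checks that
\begin{equation}\label{eq:diffs}
\begin{aligned}
E_jf(k)&=n\big(D_jf(k)-D_jf(k-1)\big),&&2\leq k\leq n-j,\\
D_j(f'')(k)&=n\big(E_jf(k+1)-E_jf(k)\big),&&1\leq k\leq n-j.
\end{aligned}
\end{equation}
Also, $E_jf(1)=\frac njs_j$ and $E_jf(n-j+1)=-\frac njs_{n-j}$. Finally, define
\[
\|f\|_*^2\coloneqq\frac1n\sum_{j=1}^{n-1}\frac1j\sum_{k=2}^{n-j}|E_jf(k)|^2+\frac{|f_1''|^2+|f_n''|^2}n.
\]
This seminorm dominates $\|f''\|$ and vanishes only on constants.

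\begin{lemma}\label{lem:ell}
For all $f\in\C^n$,
\begin{equation}\label{eq:poinc}
\Lambda(\osc f)^2\leq10\Qc(f),\qquad\Lambda[f]^2\leq10\|f\|_*^2.
\end{equation}
Let $\Gamma$ be a Lipschitz map from $\R^2$ to symmetric $2\times2$ matrices, with $\Gamma(0)=\mathbf I$. For $h\in\C^n$, define the operator $L_h^\Gamma$ by $\langle L_h^\Gamma f,\varphi\rangle=\Sc[\Gamma(Dh)Df\cdot D\varphi]$. If $\|h\|_*\leq\Lambda^{1/4}$ and $n\geq n_0(\Gamma)$, then
\begin{equation}\label{eq:ell}
\|f\|_*\leq4\|L_h^\Gamma f\|.
\end{equation}
\end{lemma}

\begin{proof}
Fix $j$. By the Cauchy--Schwarz inequality, each $f_l$ is within $(j\Qc(f)/n)^{1/2}$ of the mean of $f$ over any $j$ consecutive indices containing $l$. Consecutive means differ by $D_jf(k)/n$. Hence
\[
(\osc f)^2\leq\frac2n\sum_{k=1}^{n-j}|D_jf(k)|^2+\frac{8j}n\Qc(f).
\]
In the same way, each $s_l$ is within $(j/n)^{1/2}\|f''\|$ of some $D_jf(k)$. Since $s_0=0$, we also have $|D_jf(1)|\leq(j/n)^{1/2}\|f''\|$. So \eqref{eq:diffs} gives
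\[
[f]^2\leq\frac2n\sum_{k=2}^{n-j}|E_jf(k)|^2+\frac{8j}n\|f''\|^2.
\]
Dividing both inequalities by $j$ and summing over $j$ proves \eqref{eq:poinc}.

For any array $F$ of vectors, \eqref{eq:diffs} and summation by parts give
\begin{equation}\label{eq:sbp}
\begin{split}
-\Sc[F\cdot D(f'')]={}&\sum_j\frac1j\sum_{k=2}^{n-j}\big(F_j(k)-F_j(k-1)\big)\cdot E_jf(k)\\
&+n\sum_j\frac{F_j(1)\cdot s_j}{j^2}+n\sum_j\frac{F_j(n-j)\cdot s_{n-j}}{j^2}.
\end{split}
\end{equation}

First take $F=Df$. The first sum is then the first term of $\|f\|_*^2$. With $\sigma_j\coloneqq s_1+\dots+s_j$, the second equals
\[
\frac n2\sum_j\frac{|\sigma_j|^2-|\sigma_{j-1}|^2+|s_j|^2}{j^3}\geq\frac n2|s_1|^2=\frac{|f_1''|^2}{2n},
\]
because $j^{-3}$ is decreasing. The third is treated symmetrically. So \eqref{eq:sbp} is at least $\frac12\|f\|_*^2$.

Next take $F=(\Gamma(Dh)-\mathbf I)Df$. By \eqref{eq:diffs},
\[
n|F_j(k)-F_j(k-1)|\lesssim[h]|E_jf(k)|+[f]|E_jh(k)|.
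\]
So the first sum is $O([h]\|f\|_*^2+[f]\|h\|_*\|f\|_*)$. For the second, note that $|D_jf(1)|/j\leq\frac1j\sum_{i\leq j}|s_i|/i$. Two applications of the discrete Hardy inequality then give
\[
n\sum_j\frac{|D_jf(1)||s_j|}{j^2}\leq2n\sum_j\frac{|s_j|^2}{j^2}\leq8\|f''\|^2.
\]
So the second sum, and likewise the third, is $O([h]\|f\|_*^2)$. By \eqref{eq:poinc}, all three are $O(\Lambda^{-1/4}\|f\|_*^2)$.

Adding the two cases, for large $n$ we get $\frac14\|f\|_*^2\leq-\langle L_h^\Gamma f,f''\rangle\leq\|L_h^\Gamma f\|\|f\|_*$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rods}}
Constants may now depend on $K$, $\mathsf a$, and the $w_a$, but not on $n$. The symbol $o(1)$ refers to $n\to\infty$. For a $K$-tuple of vectors, $\Qc$ is summed over the components, and the other seminorms are maximized.

\emph{Step 1: Hamiltonian form.} Let $\psi(\xi)\coloneqq1-(1+|\xi|^2)^{-1/2}$, and define
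\[
W(f)\coloneqq\Sc[\psi(Df)],\qquad U(\ga)\coloneqq-\frac1{n^2}\sum_{a<b}\sum_{k,l}\frac1{|x_{a,k}-x_{b,l}|},\qquad\Hc(\ga)\coloneqq\sum_aW(\ga_a)+U(\ga).
\]
Up to an additive constant, $-n^2\Hc$ is the sum of the inverse distances over all pairs of particles. After multiplying time by $T\coloneqq\mathsf a/(4\pi K)$, the system \eqref{eq:ode} becomes
\[
\dot\ga=i\nabla\Hc(\ga),\qquad0\leq t\leq T,
\]
where the gradient is taken with respect to $\langle\cdot,\cdot\rangle$. We have
\[
\nabla W(f)=L_f^{\Gamma_1}f,\qquad W''(h)f=L_h^{\Gamma_2}f,
\]
where $\Gamma_1(\xi)=(1+|\xi|^2)^{-3/2}\mathbf I$ and $\Gamma_2=\nabla^2\psi$. Both maps satisfy the hypotheses of Lemma \ref{lem:ell}, and both expressions have mean zero.

For distinct points $\zeta_1,\dots,\zeta_K\in\C$, let
\[
U_0(\zeta)\coloneqq-\sum_{a<b}\int_0^1\int_0^1\big(|\zeta_a-\zeta_b|^2+(z-z')^2\big)^{-1/2}dz\,dz'.
\]
Each integral is positive and diverges as $|\zeta_a-\zeta_b|\to0$. So there is $\varrho>0$ such that $U_0(\zeta)\geq U_0(w)-1$ implies $\min_{a\neq b}|\zeta_a-\zeta_b|\geq2\varrho$. Call $\ga$ \emph{admissible} if
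\[
\|\ga\|_*\leq\Lambda^{1/4},\qquad\min_{a\neq b}|\bar\ga_a-\bar\ga_b|\geq\varrho.
\]
For admissible $\ga$, \eqref{eq:poinc} gives $[\ga]=o(1)$. So different chains are at horizontal distance at least $\varrho/2$, and for $l\leq4$,
\begin{equation}\label{eq:U}
\|\nabla U\|_\infty\lesssim1,\qquad\|U''f\|_\infty\lesssim\|f\|_\infty,\qquad|U^{(l)}[f_1,\dots,f_l]|\lesssim\prod_i\|f_i\|_\infty.
\end{equation}

\emph{Step 2: Initial data.} Consider the compact convex set of $h\in(\C^n)^K$ with $\bar h_a=w_a$ and $\|h\|_*\leq\Lambda^{1/4}$. By \eqref{eq:ell}, the kernel of the symmetric operator $L_{h_a}^{\Gamma_1}$ consists of the constants. So the problem
\[
L_{h_a}^{\Gamma_1}\ga_a=\overline{\nabla_aU(h)}-\nabla_aU(h),\qquad\bar\ga_a=w_a,
\]
has a unique solution, which depends continuously on $h$. By \eqref{eq:ell} and \eqref{eq:U}, it satisfies $\|\ga\|_*\lesssim1$. For large $n$, Brouwer's theorem gives a fixed point, which we take as $\ga(0)$.

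Write $p\coloneqq\dot\ga$ and $r\coloneqq\ddot\ga=i\Hc''(\ga)p$. By construction, $p_{a,k}(0)$ is bounded and independent of $k$. Hence $r(0)=iU''p(0)$. The entry $r_{a,k}(0)$ is thus a function of the position $x_{a,k}(0)$ with Lipschitz constant $O(1)$. Consecutive particles in a chain are at distance at most $2/n$. Therefore $[r(0)]\lesssim1$, and $\Qc(r(0))\lesssim\Lambda$.

\emph{Step 3: Energy estimate.} Let $[0,T_*]\subset[0,T]$ be the largest interval on which $\ga$ is admissible and $\|p\|_*\leq\Lambda^{1/4}$. On this interval, $[p]=o(1)$. The means $\bar p_a$ and $\bar r_a$ involve only $U$. So \eqref{eq:U} and \eqref{eq:poinc} give
\begin{equation}\label{eq:pr}
\|p\|_\infty\lesssim1,\qquad\|r\|_\infty^2\lesssim1+\Qc(r)/\Lambda.
\end{equation}
Since $\dot r=i(\Hc''r+\Hc'''[p,p,\cdot])$, we have $\Hc''[r,\dot r]+\Hc'''[p,p,\dot r]=0$. Consequently,
\[
G\coloneqq\tfrac12\Hc''[r,r]+\Hc'''[p,p,r]\qquad\text{satisfies}\qquad\dot G=\tfrac52\Hc'''[p,r,r]+\Hc^{(4)}[p,p,p,r].
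\]
The derivatives of $\psi$ are bounded, and $\nabla^2\psi(D\ga)=\mathbf I+o(1)$. So on each chain,
\begin{gather*}
W''[r,r]=(1+o(1))\Qc(r),\qquad|W'''[p,r,r]|\lesssim[p]\Qc(r),\\
|W'''[p,p,r]|+|W^{(4)}[p,p,p,r]|\lesssim[p]^2\Sc[|Dr|]\lesssim[p]^2(\Lambda+\Qc(r)).
\end{gather*}
By \eqref{eq:U} and \eqref{eq:pr}, the terms of $G$ and $\dot G$ that come from $U$ are $O(1+\Qc(r)/\Lambda)$. Thus, for large $n$,
\[
G+\Lambda\sim\Qc(r)+\Lambda,\qquad|\dot G|\lesssim G+\Lambda.
\]
Gronwall's inequality gives $\Qc(r)\lesssim\Lambda$. By \eqref{eq:pr}, $\|r\|_\infty\lesssim1$ on $[0,T_*]$.

\emph{Step 4: Conclusion.} The right sides of
\[
\nabla W(\ga_a)=-ip_a-\nabla_aU,\qquad W''(\ga_a)p_a=-ir_a-(U''p)_a
\]
are now bounded. By \eqref{eq:ell}, $\|\ga\|_*+\|p\|_*\lesssim1$ on $[0,T_*]$. Since $\osc\ga_a=o(1)$, comparing Riemann sums with integrals gives
\[
\frac d{dt}\bar\ga_a=i\,\overline{\nabla_aU(\ga)}=i\nabla_aU_0(\bar\ga)+o(1).
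\]
Hence $\frac d{dt}U_0(\bar\ga)=o(1)$, and so $\min_{a\neq b}|\bar\ga_a-\bar\ga_b|\geq2\varrho$. For large $n$, all the inequalities that define $T_*$ are therefore strict, and $T_*=T$. Finally, $\osc\ga_a\leq[\ga_a]\lesssim\Lambda^{-1/2}\to0$ uniformly on $[0,T]$.\qed

\end{document}
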